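\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{Diam}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The diameter problem for nef anticanonical bundles]{The diameter problem for compact K\"ahler manifolds with nef anticanonical bundle}
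\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a compact K\"ahler manifold $X$ has nef anticanonical bundle, then each K\"ahler class contains metrics with $\ric\ge-\epsilon$ for every $\epsilon>0$. Demailly-Peternell-Schneider (1993), P\u aun (1997) and Fu-Guo-Song-Wang (2026) used such metrics to study $\pi_1(X)$, without a uniform bound for their diameters. We show that no such bound exists in general. On certain blow-ups of $\mathbb P^2$ at nine points of a nodal cubic, the least possible diameter is comparable to $\epsilon^{-1/8}$. We determine all surfaces with this behaviour, and prove the bound $O(|\log\epsilon|^{1/2})$ for the others. Consequently, a compact K\"ahler surface has nef anticanonical bundle if and only if every K\"ahler class contains metrics of almost nonnegative Ricci curvature in the sense of Gromov. The same equivalence holds in all dimensions for manifolds of log canonical Calabi-Yau type.
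\end{abstract}

\maketitle

\section{Introduction}

All manifolds are connected and all K\"ahler metrics are smooth. We use the convention $\ric(\omega)=-\ddbar\log\omega^n$. Positive constants $c_n,C_n$ depend only on the dimension. Positive constants $c,C$ may depend on a fixed K\"ahler manifold $(X,\theta)$, but never on $\epsilon$. All of them may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{Motivation}

Let $(X,\theta)$ be a compact K\"ahler manifold of dimension $n$. By the Aubin-Yau theorem, $-K_X$ is nef if and only if the quantity
\[
\sd(\epsilon):=\inf\big\{\diam(X,\omega)\ :\ \omega\in[\theta],\ \ric(\omega)\ge-\epsilon\omega\big\}
\]
is finite for every $\epsilon>0$. This observation of Demailly-Peternell-Schneider \cite{DPS93} makes nefness resemble Gromov's condition of almost nonnegative Ricci curvature. The two conditions are normalized differently: nefness fixes the K\"ahler class, while Gromov's condition fixes the diameter. We say that \emph{$[\theta]$ contains metrics of almost nonnegative Ricci curvature} if for each $\delta>0$ there is $\omega\in[\theta]$ with $\diam(X,\omega)^2\,\ric(\omega)\ge-\delta\omega$.

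\begin{question}\label{q}
Suppose that $-K_X$ is nef.
\begin{enumerate}
\item Is $\sd(\epsilon)$ bounded as $\epsilon\to0$?
\item Does $\epsilon\,\sd(\epsilon)^2$ tend to $0$, so that $[\theta]$ contains metrics of almost nonnegative Ricci curvature?
\end{enumerate}
\end{question}

The missing diameter bound has affected the subject from the start. In \cite{DPS93,Pau97} it is replaced by a length estimate for generators of $\pi_1(X)$. P\u aun \cite{Pau01} studied the Albanese map under a diameter hypothesis, and Fang \cite{Fan06} had to allow for noncompact limits. Fu-Guo-Song-Wang \cite[\S2.3]{FGSW1} meet the same difficulty for singular varieties and use the same substitute.

There has since been much progress on the conjectures discussed in \cite{FGSW1}. See \cite{GSS1} for the RCD property, \cite{FGSW2,BF26} for fundamental groups of regular loci, and \cite{OAI} for Campana's abelianity conjecture. Question \ref{q} concerns the metrics themselves. A positive answer to (1) is known when $c_1(X)$ contains a positive current with klt singularities, since the volume densities can then be kept bounded in some $L^p$ with $p>1$; see \cite{FGS20,GPSS,GSS2}. Surfaces with Hermitian semipositive $-K_X$ were recently classified by Chen-Filip-Sun-Tosatti-Zhang \cite{CFSTZ}. To our knowledge, no example with unbounded $\sd(\epsilon)$ was known, and (2) was open even for surfaces.

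\subsection{Main results}

We answer (1) negatively in every dimension $n\ge2$, and (2) positively for surfaces. The extremal surfaces are the ones on which Koike \cite{Koi17} showed that a nef anticanonical bundle need not be semipositive.

\begin{definition}
A compact K\"ahler surface $X$ is \emph{of Koike type} if $|-K_X|$ contains a cycle of rational curves $D$ such that $\cO_D(D)$ has degree zero on each component but is not unitary flat. A rational curve with one node counts as a cycle.
\end{definition}

Such a surface has nef anticanonical bundle. For an example, blow up nine smooth points of a nodal plane cubic, and let $D$ be the strict transform. Then $\cO_D(D)\in\mathrm{Pic}^0(D)\simeq\C^*$, and the surface is of Koike type unless this number has modulus one.

\begin{theorem}\label{thm:main}
Let $(X,\theta)$ be a compact K\"ahler surface with $-K_X$ nef, and let $\epsilon>0$ be small.
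\begin{enumerate}
\item If $X$ is of Koike type, then $\sd(\epsilon)\asymp\epsilon^{-1/8}$.
\item Otherwise $\sd(\epsilon)\le C|\log\epsilon|^{1/2}$.
\end{enumerate}
\end{theorem}

The lower bound in (1) holds for every metric in $[\theta]$ with $\ric\ge-\epsilon$, however it is constructed. It does not follow from the failure of semipositivity alone. The ruled surface given by the nonsplit extension of $\cO$ by $\cO$ over an elliptic curve has no semipositive anticanonical metric. Yet it is an arbitrarily small deformation of a product, so its $\sd(\epsilon)$ is bounded.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item For every $n\ge2$ there is a projective $n$-fold with nef anticanonical bundle and a K\"ahler class for which $\sd(\epsilon)\asymp\epsilon^{-1/8}$.
\item A compact K\"ahler surface has nef anticanonical bundle if and only if some, equivalently every, K\"ahler class contains metrics of almost nonnegative Ricci curvature.
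\end{enumerate}
\end{corollary}

Both halves of Theorem \ref{thm:main}(1) have qualitative versions in all dimensions.

\begin{theorem}\label{thm:lc}
Let $(X,\theta)$ be a compact K\"ahler manifold with $-K_X$ nef. Suppose there is an effective $\R$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and $-(K_X+\Delta)$ is Hermitian semipositive, for instance numerically trivial. Then $\epsilon\,\sd(\epsilon)^2\to0$.
\end{theorem}

\begin{theorem}\label{thm:unbdd}
Let $(X,\theta)$ be a compact K\"ahler manifold with $-K_X$ nef. Suppose that every $f\in\PSH(X,\ric(\theta))$ satisfies $e^{-f}\notin L^1$ and $e^{-pf}\in L^1$ for all $0<p<1$. Then $\sd(\epsilon)\to\infty$.
\end{theorem}

We do not settle Question \ref{q}(2) in full. For $n\ge3$ we prove it only under the hypothesis of Theorem \ref{thm:lc}.

\subsection{Strategy and main idea of the proof}

The metrics in $[\theta]$ with $\ric\ge-\epsilon$ are the solutions of
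\[
(\theta+\ddbar\varphi)^n=e^{\epsilon\varphi-f}\theta^n,\qquad f\in\cP_\epsilon:=\PSH(X,\ric(\theta)+\epsilon\theta),
\]
with $f$ smooth. The proof has three ingredients.
\begin{itemize}
\item[(a)] Under almost nonnegative Ricci curvature, the squared diameter is comparable to the best constant in the Skoda-Tian inequality. One direction is in the spirit of \cite{FGS20} and uses an auxiliary Monge-Amp\`ere equation as in \cite{GPS}. The other uses the convexity theorem of Berman-Berndtsson \cite{BB17}. For Calabi-Yau degenerations these two quantities were estimated in \cite{Li,LT}.
\item[(b)] By (a), the function $\eta\mapsto\log\int_Xe^{-(1-\eta)f}\theta^n$ is affine up to a bounded error for $0\le\eta\le c\,\diam^{-2}$.
\item[(c)] On a surface of Koike type, this function equals $-2\log\eta+O(1)$ for $C\epsilon^{1/4}\le\eta\le1/2$, uniformly over normalized $f\in\cP_\epsilon$. This is an effective form of the theorems of Koike \cite{Koi17} and Demailly-Koll\'ar \cite{DK01}.
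\end{itemize}
Comparing (b) and (c) gives $\diam^2\ge c\epsilon^{-1/4}$.

The exponent arises as follows. Let $t=-\log|s|^2$, where $s$ defines $D$. Ueda \cite{Ued91} and Koike showed that $t^2$ is the critical growth rate for plurisubharmonic functions near $D$. The function $f+t$ has slope at most $1$ in $t$, and an error $\epsilon\theta$ lets it pass from quadratic to linear growth only at depth $T\approx\epsilon^{-1/2}$. So the best available weight is $e^{-t^2/T}$, which spreads the volume over a range of $t$ of length $\sqrt T\approx\epsilon^{-1/4}$.

Section \ref{sec:skoda} establishes (a) and (b) and proves Theorem \ref{thm:unbdd}. Section \ref{sec:upper} proves Theorem \ref{thm:lc} and Theorem \ref{thm:main}(2). Section \ref{sec:koike} treats surfaces of Koike type. Two analytic estimates are proved in the appendices.

\section{From diameter to exponential integrability}\label{sec:skoda}

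\subsection{The Skoda constant}

For a K\"ahler form $\omega$, let $\PSH_0(\omega)$ be the set of $\omega$-psh functions with supremum $0$, and put $\MA_\omega(\varphi)=(\omega+\ddbar\varphi)^n/\int_X\omega^n$. For a probability measure $\nu$, define
\[
\Sk(\omega,\nu):=\inf\Big\{B>0:\int_Xe^{-u/B}d\nu\le2\ \text{ for all }u\in\PSH_0(\omega)\Big\}.
\]
This is positive and finite when $\nu$ has bounded density, by the Skoda-Tian inequality. Jensen's inequality shows that, for $M\ge2$,
\begin{equation}\label{eq:jensen}
\sup_{u\in\PSH_0(\omega)}\int_Xe^{-u/B}d\nu\le M\quad\Longrightarrow\quad\Sk(\omega,\nu)\le B\log_2M.
\end{equation}
Hence, if $\nu'\le M\nu$ and $\omega'=\omega+\ddbar\varphi$ is K\"ahler, then
\begin{equation}\label{eq:rules}
\Sk(\omega,\nu')\le\log_2(2M)\,\Sk(\omega,\nu),\qquad\Sk(\omega',\nu)\le\Sk(\omega,\nu)+2\osc\varphi.
\end{equation}

We use Ko\l odziej's estimate \cite{Kol98} in the following uniform form. It is \cite[Theorem A]{DGG} applied to $\omega/\Sk(\omega,\nu)$.

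\begin{lemma}\label{lem:linfty}
If $\Sk(\omega,\nu)<\infty$, the $\omega$-psh solution of $\MA_\omega(\varphi)=\nu$ is bounded, and $\osc\varphi\le C_n\Sk(\omega,\nu)$.
\end{lemma}

\begin{proposition}\label{prop:compare}
Let $(X,\omega)$ be a compact K\"ahler manifold with $\ric(\omega)\ge-\epsilon\omega$. Put $\mu=\MA_\omega(0)$, $B=\Sk(\omega,\mu)$ and $A=\diam(X,\omega)^2$.
\begin{enumerate}
\item If $\epsilon B\le c_n$, then $A\le C_nB$.
\item If $\epsilon A\le c_n$, then $B\le C_nA$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (2) is proved in Appendix \ref{app:entropy}. For (1), there are two disjoint open balls of radius $\sqrt A/2$, so one of them, say $U$, has $\mu(U)\le1/2$. Choose a smooth $F$ with $0<F\le2$, $\int F\,d\mu=1$ and $F\ge3/2$ on $U$. By Yau's theorem there is a smooth $\psi\in\PSH_0(\omega)$ with $\MA_\omega(\psi)=F\mu$. Lemma \ref{lem:linfty} and \eqref{eq:rules} give $\psi\ge-C_nB$.

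By the arithmetic-geometric mean inequality, $\mathrm{tr}_\omega\ddbar\psi\ge n(F^{1/n}-1)\ge c_n$ on $U$. So the positive function $v=B-\psi$ satisfies $-\Delta_\omega v\ge c_nv/B$ on $U$. Barta's inequality and Cheng's comparison theorem \cite{Che75} now bound the first Dirichlet eigenvalue of $U$ from both sides:
\[
c_n/B\le\lambda_1(U)\le C_n(1/A+\epsilon).
\]
This proves (1).
\end{proof}

\subsection{An existence criterion and an obstruction}

From now on $-K_X$ is nef and $0<\epsilon\le1$. When $e^{-f}$ is integrable, $\nu_f$ denotes the probability measure proportional to $e^{-f}\theta^n$. We also write
\[
Z_f(\eta):=\log\int_Xe^{-(1-\eta)f}\theta^n.
\]

\begin{lemma}\label{lem:exist}
Let $f\in\cP_\epsilon$ with $e^{-f}\in L^1$. If $\Sk(\theta,\nu_f)\le B\le c_n/\epsilon$, then $\sd(\epsilon)^2\le C_nB$.
\end{lemma}

\begin{proof}
The class of $\ric(\theta)+\epsilon\theta$ is K\"ahler, so $f$ is a decreasing limit of smooth $f_j\in\cP_\epsilon$ by \cite{BK07}. For large $j$ we have $\nu_{f_j}\le2\nu_f$. After doubling $B$, we may therefore assume that $f$ is smooth.

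Solve $\MA_\theta(\varphi)=e^{\epsilon\varphi}\nu_f$ and $\MA_\theta(\psi)=\nu_f$. The metric $\omega=\theta+\ddbar\varphi$ satisfies
\[
\ric(\omega)=\ric(\theta)+\ddbar f-\epsilon\ddbar\varphi\ge-\epsilon\omega.
\]
We have $\varphi\le0$ at a maximum point of $\varphi-\psi$, and $\varphi\ge0$ at a minimum point. Hence $|\varphi|\le\osc\psi\le C_nB$. By \eqref{eq:rules}, $\Sk(\omega,\MA_\omega(0))\le C_nB$, and Proposition \ref{prop:compare}(1) applies.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $\omega\in[\theta]$ satisfy $\ric(\omega)\ge-\epsilon\omega$, and suppose that $\diam(X,\omega)^2\le A\le c/\epsilon$. Then there are a smooth $f\in\cP_\epsilon$ with $\sup f=0$ and real numbers $a,b$ such that
\[
|Z_f(\eta)-a-b\eta|\le\log4\qquad\text{for }0\le\eta\le c/A.
\]
\end{lemma}

\begin{proof}
Write $\omega=\theta+\ddbar\varphi$ and $\mu=\MA_\omega(0)=e^{\epsilon\varphi-f}\theta^n$, choosing the constant in $\varphi$ so that $\sup f=0$. The Ricci bound says exactly that $f\in\cP_\epsilon$. Fix $M>0$ with $\ric(\theta)+\theta\le M\theta$. Then $u_1=-\varphi$ and $u_2=f/M-\varphi$ are $\omega$-psh, and
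\[
e^{-(1-\eta)f}\theta^n=\exp\big((\epsilon-M\eta)u_1+M\eta u_2\big)\mu.
\]
Replacing $u_i$ by $v_i=u_i-\sup u_i$ changes the logarithm of the total mass by an affine function of $\eta$.

By Proposition \ref{prop:compare}(2), $B=\Sk(\omega,\mu)\le C_nA$. So we may assume $\epsilon B\le1$ and $M\eta B\le1$. The new total mass is then at most $\int e^{-M\eta v_1}d\mu\le2$. It is at least $1/4$ by Jensen's inequality, since $\int v_i\,d\mu\ge-B\log2$.
\end{proof}

We recall the semicontinuity theorem of Demailly-Koll\'ar \cite[Main Theorem 0.2]{DK01}. If psh functions $u_j$ converge to $u$ in $L^1_{\mathrm{loc}}$, and $e^{-p'u}$ is locally integrable for some $p'>p>0$, then $e^{-pu_j}\to e^{-pu}$ in $L^1_{\mathrm{loc}}$.

\begin{proof}[Proof of Theorem \ref{thm:unbdd}]
Suppose that $\sd(\epsilon_j)$ is bounded along a sequence $\epsilon_j\to0$. Lemma \ref{lem:affine} gives normalized $f_j\in\cP_{\epsilon_j}$ such that $Z_{f_j}$ is within $\log4$ of an affine function on a fixed interval $[0,\eta_1]$, with $\eta_1<1$. A subsequence converges in $L^1$ and almost everywhere to some $f\in\cP_0$.

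By Demailly-Koll\'ar, $Z_{f_j}(\eta_1)$ and $Z_{f_j}(\eta_1/2)$ are bounded. Hence $Z_{f_j}(0)$ is bounded. Fatou's lemma gives $e^{-f}\in L^1$, contrary to the hypothesis.
\end{proof}

\section{Proof of the upper bounds in the log canonical and flat cases}\label{sec:upper}

\subsection{The log canonical case}

Let $\Delta$ be as in Theorem \ref{thm:lc}. There is $f_0\in\cP_0$ with $f_0\le0$ such that $\ric(\theta)+\ddbar f_0-2\pi[\Delta]$ is a smooth semipositive form.

\begin{lemma}\label{lem:lc}
For $0<\kappa\le1/2$ we have $\Sk(\theta,\nu_{(1-\kappa)f_0})\le C/\kappa$.
\end{lemma}

\begin{proof}
Put $I(\kappa)=\int_Xe^{-(1-\kappa)f_0}\theta^n$. On a log resolution the integrand is locally comparable to $\prod|z_i|^{2k_i-2(1-\kappa)a_i}$, with $0\le a_i\le k_i+1$. Hence $I(\kappa)\asymp\kappa^{-l}$ for an integer $0\le l\le n$.

Let $B_0=\Sk(\theta,\nu_0)$ and $u\in\PSH_0(\theta)$. Since $(1-\kappa)/(1-\kappa/2)\le1-\kappa/2$, H\"older's inequality gives
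\[
\int_Xe^{-\kappa u/(2B_0)}e^{-(1-\kappa)f_0}\theta^n\le I(\kappa/2)^{1-\kappa/2}\Big(\int_Xe^{-u/B_0}\theta^n\Big)^{\kappa/2}\le CI(\kappa).
\]
Now apply \eqref{eq:jensen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lc}]
Fix a small $\delta>0$. Since $-K_X$ is nef, there is a smooth $g\in\cP_\delta$. Let $\kappa\le1/2$ satisfy $\kappa\sup|g|\le1$, and put
\[
f=(1-\kappa)f_0+\kappa g\in\cP_{\kappa\delta}.
\]
Then $\nu_f\le e^2\nu_{(1-\kappa)f_0}$, so $\Sk(\theta,\nu_f)\le C/\kappa$ with $C$ independent of $\delta$. Lemma \ref{lem:exist} applies with $\epsilon=\kappa\delta$ and gives $\epsilon\,\sd(\epsilon)^2\le C\delta$. This holds for all sufficiently small $\epsilon$, and $\delta$ is arbitrary.
\end{proof}

\subsection{The unitary flat case}

If $s$ is a section of $-K_X$, then $|s|$ denotes its norm in the metric induced by $\theta^n$.

\begin{lemma}\label{lem:flat}
Let $X$ be a surface and let $D\in|-K_X|$ be defined by $s$. Let $\pi:Y\to X$ be a sequence of blow-ups over $D$ such that $E=(\pi^*D)_{\mathrm{red}}$ has simple normal crossings. If $\pi^*\cO_X(D)|_E$ is unitary flat, then $\sd(\epsilon)^2\le C|\log\epsilon|$ for small $\epsilon$.
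\end{lemma}

\begin{proof}
Choose $\psi\in\PSH_0(\theta)$ such that $\theta+\ddbar\psi$ extends from $X\setminus D$ to a K\"ahler form $\omega_Y$ on $Y$. Extend the local flat unitary frames holomorphically off $E$. Patch the corresponding local metrics by a partition of unity that is constant near each node of $E$. This gives a smooth metric $h$ on $\pi^*\cO_X(D)$ whose curvature $\Theta$ vanishes near the nodes and pulls back to zero on each component of $E$.

Near a smooth point of $E=\{z_2=0\}$ we have $\Theta_{1\bar1}=O(|z_2|)$, and the other coefficients are bounded. Put $t=-\log|s|_h^2$. By the Cauchy-Schwarz inequality, there is $a>0$ with
\[
\ddbar t=\Theta\ge-Ce^{-at}\big(\omega_Y+\sqrt{-1}\partial t\wedge\bar\partial t\big)\quad\text{on }Y\setminus E.
\]
For small $\tau>0$, set $v=a^{-1}\log(1+\tau e^{at})$ and $p=\tau/(e^{-at}+\tau)$. Then
\[
\ddbar v=p\,\Theta+\frac{a\,p\,e^{-at}}{e^{-at}+\tau}\sqrt{-1}\partial t\wedge\bar\partial t.
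\]
Where $t$ exceeds a fixed constant, this is at least $-Cpe^{-at}\omega_Y\ge-C\tau\omega_Y$. On the remaining compact set $p\le C\tau$, so the same bound holds.

Let $\epsilon=C\tau$. The function $f=v+\log|s|^2+\epsilon\psi$ is bounded above, so it extends to an element of $\cP_\epsilon$. It satisfies $|f-\epsilon\psi|\le C|\log\epsilon|$. With $B_0$ as above, Cauchy-Schwarz gives $\int e^{-u/(2B_0)}d\nu_f\le\epsilon^{-C}$ for all $u\in\PSH_0(\theta)$. We conclude by \eqref{eq:jensen} and Lemma \ref{lem:exist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
If $-K_X$ is semipositive, then $\sd(\epsilon)$ is bounded by Yau's theorem. This covers the cases $K_X\equiv0$ and $K_X^2>0$, the latter because $-K_X$ is then semiample. Otherwise $K_X^2=0$, and by the classification of surfaces \cite{BHPV}, $X$ is rational or a $\mathbb P^1$-bundle over an elliptic curve.

Suppose $X=\mathbb P(V)$ over an elliptic curve. Nefness means that $V$ is semistable. If $V$ is polystable, then $-K_X$ is semipositive. If not, then $-K_X\sim2E$ for a smooth elliptic curve $E$ with trivial normal bundle, and Lemma \ref{lem:flat} applies.

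Suppose $X$ is rational. Riemann-Roch gives $D\in|-K_X|$, and $D$ has degree zero on each of its components. It is connected because $H^1(X,K_X)=0$. It is not a multiple divisor because it has degree one on a $(-1)$-curve. So $D$ has one of the non-multiple types in Kodaira's list of elliptic fibres.

If $D$ is smooth, every line bundle of degree zero on it is unitary flat. If $D$ is a cycle, $\cO_D(D)$ is unitary flat because $X$ is not of Koike type. For the other types, the curve $E$ in Lemma \ref{lem:flat} is a tree of rational curves, so $\pi^*\cO_X(D)|_E$ is trivial. Lemma \ref{lem:flat} applies in every case.
\end{proof}

\section{Proof of the sharp estimate for surfaces of Koike type}\label{sec:koike}

In this section $X$ is of Koike type, $D=\{s=0\}$ has $k$ components, $|s|\le1$, and $\epsilon$ is small. We may take $f_0=\log|s|^2$ in Lemma \ref{lem:lc}, and then $I(\kappa)\asymp\kappa^{-2}$. The elements of $\cP_\epsilon$ are exactly the functions $h+\log|s|^2$ that are bounded above, with $h$ an $\epsilon\theta$-psh function on $X\setminus D$.

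\subsection{Toric coordinates near the cycle}\label{ss:chart}

Take a neighbourhood of $D$ that retracts onto $D$. In its universal cover, $D$ lifts to an infinite chain of $(-2)$-curves $C_j$, $j\in\mathbb Z$. A generator $\sigma$ of the deck group sends $C_j$ to $C_{j+k}$.

The subchain $|j|\le10k$ contracts to a singularity of type $A$. So it has a neighbourhood isomorphic to a neighbourhood of the exceptional set in the toric resolution. This gives toric coordinates $(\zeta,w)$ with $\mathrm{ord}_{C_j}\zeta=j$ and $\mathrm{ord}_{C_j}w=1$. Put
\[
x=-\log|\zeta|^2,\qquad t=-\log|w|^2,\qquad U_r=\{t>t_0,\ |x|<rkt\}\subset(\C^*)^2\quad(r\le9).
\]
Here $t_0$ is a large constant, which we increase finitely many times. Let $\pi:U_9\to X\setminus D$ be the projection. Its fibres have bounded cardinality, and we omit $\pi^*$ from the notation.

For a $(1,0)$-form $\xi$ we write $|\xi|^2=\sqrt{-1}\xi\wedge\bar\xi$. Derivatives are measured in the flat metric $\beta=|\partial x|^2+|\partial t|^2$. Since $s^{-1}$ is a $2$-form with simple poles along $D$ and no zeros,
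\begin{equation}\label{eq:vol}
-\log|s|^2=t+O(1),\qquad|s|^{-2}\theta^2\asymp\beta^2.
\end{equation}

The functions $(w\circ\sigma)/w$ and $(\zeta\circ\sigma)/(\zeta w^k)$ are holomorphic units near the subchain $|j|\le8k$, hence constant on it. So on $U_7$,
\begin{equation}\label{eq:sigma}
\sigma(\zeta,w)=\big(\alpha'\zeta w^k(1+O(w)),\ \alpha w(1+O(w))\big).
\end{equation}
On $U_6$ the derivatives of the error terms are also $O(e^{-t/2})$, by Cauchy's estimates.

The constant $\alpha^{\pm1}$ is the monodromy of $\cO_D(D)$, so $\ell:=-\log|\alpha|^2\ne0$. Reversing the chain if necessary, we assume $\ell>0$. After rescaling $w$, the monomial part of $\sigma$ acts on the $(x,t)$-plane by
\begin{equation}\label{eq:sigma0}
\sigma_0(x,t)=\big(x+k(t+\ell/2),\ t+\ell\big).
\end{equation}
Since $\sigma$ shifts $x/t$ by $k+O(1/t)$, the set $\pi(U_1)\cup D$ is a neighbourhood of $D$.

\begin{lemma}\label{lem:pot}
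On $U_9$ we have $\theta=\ddbar\phi$ with $|\phi|\le Ct$. Moreover, on $U_6$,
\[
\phi\circ\sigma-\phi=b_1x+b_2t+b_3+O(e^{-t/2})\quad\text{in }C^2,
\]
for constants $b_i$ with $b_1>0$.
\end{lemma}

\begin{proof}
On a suitable neighbourhood of the subchain, $H^1(\cO)=0$ and the classes of the $C_j$ span $H^2(\R)$. Hence $\theta=\ddbar\phi+2\pi\sum a_j[C_j]$, where $\phi$ has logarithmic singularities along the $C_j$.

The second differences $a_{j-1}-2a_j+a_{j+1}=\frac1{2\pi}\int_{C_j}\theta$ are positive and $k$-periodic. So $a_{j+k}-a_j=b_1j+b_2$ with $b_1>0$. The function $\phi\circ\sigma-\phi-b_1x-b_2t$ is then pluriharmonic near the subchain $|j|\le8k$. It is the real part of a holomorphic function, which is constant on that subchain.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
We have $\sd(\epsilon)^2\le C\epsilon^{-1/4}$.
\end{proposition}

\begin{proof}
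\emph{Step 1: two functions near $D$.} Normalizing a bump function of $x/t$, we obtain $\chi\ge0$, supported in $\{|x|<kt\}$, with $\sum_j\chi\circ\sigma^j=1$ and $|\nabla^i\chi|\le Ct^{-i}$ for $i\le2$. For a function $F$ on $U_6$, the sum $F^\flat=\sum_j(\chi F)\circ\sigma^j$ descends to a punctured neighbourhood of $D$. On $U_1$ it satisfies
\[
F^\flat-F=\sum_{|j|\le2}(\chi\circ\sigma^j)(F\circ\sigma^j-F).
\]

The polynomial $q=t^2-2\ell x/k$ is invariant under $\sigma_0$. By \eqref{eq:sigma}, $Q:=q^\flat$ equals $q+O(e^{-t/3})$ in $C^2$. Thus
\begin{equation}\label{eq:Q}
\ddbar Q=2|\partial t|^2+O(e^{-t/3}),\qquad\partial Q=2t\,\partial t-\tfrac{2\ell}k\partial x+O(e^{-t/3}).
\end{equation}

Next let $F=\frac{b_1}{2k}\frac{x^2}t+(\frac{b_2}k-\frac{b_1}2)x-\phi$. By Lemma \ref{lem:pot}, the linear terms in $F\circ\sigma-F$ cancel, and $|\nabla^i(F\circ\sigma-F)|\le Ct^{-i}$ for $i\le2$. So $\rho:=F^\flat$ satisfies $|\rho|\le Ct$ and
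\begin{equation}\label{eq:rho}
\theta+\ddbar\rho\ge\frac ct|\xi|^2-\frac C{t^2}\beta,\qquad\text{where }\xi=\partial x-\frac xt\partial t.
\end{equation}

\emph{Step 2: the weight.} Let $T=K\epsilon^{-1/2}$, with $K$ a large constant chosen below. Define a $C^2$ function $G$ by
\[
G(\tau)=\frac{\tau^2}{8T}\quad(\tau\le T),\qquad G'(\tau)=\frac12-\frac T{4\tau}\quad(\tau\ge T).
\]
Put $\tau=\sqrt Q=t+O(1)$ and
\[
h_1=G(\tau)-T^{-1}\log Q+\epsilon\rho.
\]
We claim that $h_1$ is $\epsilon\theta$-psh on $U_1$, with $t_0$ independent of $\epsilon$.

Suppose first that $\tau\le T$. By \eqref{eq:Q}, $|\partial t|^2+Q^{-2}|\partial Q|^2\ge ct^{-4}\beta$. This absorbs the exponentially small errors, so $\ddbar(Q/8-\log Q)\ge\frac1{16}|\partial t|^2$. Since $\epsilon\le1/T$ for small $\epsilon$, \eqref{eq:rho} gives
\[
\epsilon\theta+\ddbar h_1\ge\frac{|\partial t|^2}{16T}+\frac{c\epsilon}t|\xi|^2-\frac{C\epsilon}{t^2}\beta\ge\epsilon\Big(\frac ct-\frac C{t^2}\Big)\beta\ge0.
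\]

Suppose now that $\tau\ge T$. By \eqref{eq:Q}, $\partial\tau=\partial t+O(1/t)$ and
\[
\ddbar\tau=\frac{|\partial t|^2-|\partial\tau|^2}\tau+O(e^{-t/3})\ge-\frac T{4\tau^2}|\partial\tau|^2-\frac C{Tt^2}\beta.
\]
We have $G''=T/(4\tau^2)$, $0\le G'\le1/2$ and $\ddbar\log Q=O(t^{-2})$. Therefore
\[
\epsilon\theta+\ddbar h_1\ge\frac T{8\tau^2}|\partial\tau|^2+\frac{c\epsilon}t|\xi|^2-\frac C{Tt^2}\beta\ge\frac{cK^2-C}{Tt^2}\beta.
\]
The last step uses $|\partial\tau|^2+|\xi|^2\ge c\beta$, together with $T\ge K$ and $\epsilon=K^2/T^2$. The claim follows once $K$ is fixed large enough.

\emph{Step 3: the Skoda constant.} On each fixed bounded range of $t$ we have $h_1=O(1/T)$. So for a suitable $C$, the function $h=\max(h_1,C/T)$ extends by a constant to an $\epsilon\theta$-psh function on $X\setminus D$. Since $h\le t+C$, the function $f=h+\log|s|^2$ lies in $\cP_\epsilon$.

Put $\kappa=T^{-1/2}$. From $G(\tau)\ge2\kappa\tau-8$ we get $h\ge\kappa t-C$, so $e^{-f}\le Ce^{-(1-\kappa)f_0}$. Also $h\le C$ for $t\le1/\kappa$, so $\int e^{-f}\theta^2\ge c\kappa^{-2}$ by \eqref{eq:vol}. Hence $\nu_f\le C\nu_{(1-\kappa)f_0}$. Lemmas \ref{lem:lc} and \ref{lem:exist} give $\sd(\epsilon)^2\le C/\kappa\le C\epsilon^{-1/4}$.
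\end{proof}

\subsection{Averages over tori}

Let $f\in\cP_\epsilon$ be any smooth function with $\sup f=0$. The function
\[
u=f-\log|s|^2+\epsilon\phi
\]
is psh on $U_9$, and $u\le(1+C\epsilon)t+C$. Let $H(x,t)$ be its average over the arguments of $\zeta$ and $w$. This is a convex function. A \emph{cell} is the preimage in $(\C^*)^2$ of a unit square of the $(x,t)$-plane.

\begin{lemma}\label{lem:H}
The following hold on $U_2$, with constants independent of $f$.
\begin{enumerate}
\item $-C(1+\sqrt\epsilon\,t)\le H\le C(1+\sqrt\epsilon\,t^2)$.
\item $|\partial_xH|\le C(t^{-1}+\epsilon)$.
\item $-C(t^{-1}+\sqrt\epsilon)\le\partial_tH\le\min\{1+C\epsilon,\ C(t^{-1}+\sqrt\epsilon\,t)\}$.
\item The $L^1$ norm of $u-H$ on each cell is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: rough bounds and (4).} Since $\|f\|_{L^1}\le C$, the convex function $H$ is bounded near a fixed point of the cone. Together with $H\le Ct$, convexity gives $|H|\le Ct$, and then $|\nabla H|\le C$ on $U_7$. So on each cell in $U_7$, the function $u$ has $L^1$ norm at most $Ct$, and the positive measure $\Delta_\beta u$ has mass at most $C$.

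On $(\C^*)^2=\R^2\times(S^1)^2$, consider functions with zero mean on every torus. On these, the inverse of $\Delta_\beta$ is convolution with an integrable kernel that decays exponentially, as does its gradient. Apply this to $u-H$ multiplied by a cutoff function of $(x,t)$ that equals $1$ within distance $ct$ of the given cell. The $L^1$ norm of $u-H$ on that cell is then at most $C+Ct^3e^{-ct}$. This proves (4).

\emph{Step 2: approximate invariance and (2).} We claim that on $U_5$,
\begin{equation}\label{eq:inv}
|H\circ\sigma_0-H|\le CE(t),\qquad E(t):=\epsilon t+e^{-t/10}.
\end{equation}
Indeed, $|u\circ\sigma-u|\le C\epsilon t$. Integrate this against a bump function of $(x,t)$ of total mass one and width $\delta=e^{-t/10}$. By \eqref{eq:sigma} and a change of variables, replacing $\sigma$ by its monomial part costs at most $Ct\delta^{-3}e^{-t/2}$. Removing the bump function costs at most $C\delta$, because $H$ is Lipschitz. This proves \eqref{eq:inv}.

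Put $g(t)=H(0,t)$. For $|j|\le4$, the point $\sigma_0^j(0,t-j\ell)$ has the form $(jkt+O(1),t)$. The value of $H$ there is $g(t)+O(1+\epsilon t)$. Convexity in $x$ now gives (2), and hence
\begin{equation}\label{eq:Hg}
|H(x,t)-g(t)|\le C(1+\epsilon t)\quad\text{on }U_2.
\end{equation}

\emph{Step 3: the upper bound in (1).} Consider the three collinear points
\[
\sigma_0^{-1}(0,t+\ell)=(-k(t+\tfrac\ell2),t),\qquad(0,t),\qquad\sigma_0(0,t-\ell)=(k(t-\tfrac\ell2),t).
\]
Let $\gamma(t)=(g(t+\ell)-g(t))/(t+\ell/2)$. Convexity at these points and \eqref{eq:inv} give
\[
\gamma(t-\ell)\le\gamma(t)+C(\epsilon+e^{-t/10}).
\]
Also $|\gamma(t)|\le C/t$. Iterating $J=\lceil\epsilon^{-1/2}\rceil$ times, we find
\[
\gamma(t)\le\gamma(t+J\ell)+C(J\epsilon+e^{-t/10})\le C(\sqrt\epsilon+e^{-t/10}).
\]
Summing the increments of $g$ gives $g(t)\le C(1+\sqrt\epsilon\,t^2)$.

\emph{Step 4: the lower bound in (1).} The midpoint of $\sigma_0(0,t)$ and $\sigma_0^{-1}(0,t)$ is $(k\ell/2,t)$. Thus $H(k\ell/2,t)\le g(t)+CE(t)$. Since $\ell>0$, this gives $\partial_xH(0,t)\le CE(t)$. Evaluating the tangent line at $x=-k(t+\ell/2)$, we get
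\[
g(t+\ell)-g(t)\ge-CtE(t).
\]
Summation gives $g\ge-C$ for $t\le\epsilon^{-1/4}$. At $t=\epsilon^{-1/4}$ the increment is at least $-C\sqrt\epsilon$, and by convexity so are all later increments. Hence $g(t)\ge-C(1+\sqrt\epsilon\,t)$. With \eqref{eq:Hg}, this proves (1).

\emph{Step 5: proof of (3).} The bound $\partial_tH\le1+C\epsilon$ follows from convexity and $H\le(1+C\epsilon)t+C$. The other two bounds follow from (1), (2) and the convexity inequalities
\[
t\,\partial_tH\le H(x,2t)-H(x,t),\qquad x\,\partial_xH+(t-t_1)\partial_tH\ge H(x,t)-H(0,t_1),
\]
where $(0,t_1)$ is a fixed point of the cone and $t\ge2t_1$.
\end{proof}

\subsection{An effective integrability estimate}

\begin{proposition}\label{prop:eff}
There is $C_0$ such that, for small $\epsilon$ and every smooth $f\in\cP_\epsilon$ with $\sup f=0$,
\[
\int_Xe^{-(1-\eta)f}\theta^2\asymp\eta^{-2}\qquad\text{whenever }C_0\epsilon^{1/4}\le\eta\le1/2.
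\]
The constants are independent of $f$, $\epsilon$ and $\eta$.
\end{proposition}

\begin{proof}
By \eqref{eq:vol}, the integrand on $U_2$ is
\begin{equation}\label{eq:integrand}
\exp\big(-(1-\eta)u-\eta t+O(1+\epsilon t)\big)\beta^2.
\end{equation}
For $t\le2t_0/\eta$, Lemma \ref{lem:H}(1) gives $H\le C$. Jensen's inequality on each torus then gives the lower bound $c\eta^{-2}$.

For the upper bound, we first estimate the mass of $\ddbar u$. For $R\ge1$, use the coordinates $z=(R^{-1}\log\zeta,\log w)$ on the universal cover of $(\C^*)^2$, and put
\[
\lambda(z,r)=\frac1{4\pi^2r^2}\int_{B(z,r)}(\Delta_1u+\Delta_2u),
\]
where $\Delta_i$ is the Euclidean Laplacian in $z_i$. We claim that
\begin{equation}\label{eq:mass}
\lambda(z,1)\le(1+4/R)\osc\partial_tH+CR\osc\partial_xH.
\end{equation}
The oscillations are taken over the projection to the $(x,t)$-plane of the unit bidisc about $z$.

Each $\Delta_iu$ is nonnegative. It has period $2\pi/R$ in $\mathrm{Im}\,z_1$ and period $2\pi$ in $\mathrm{Im}\,z_2$. Lengthen each vertical chord of the unit disc in $z_1$ to a whole number of periods. The resulting set has area at most $\pi(1+4/R)$. Enlarge the unit disc in $z_2$ to a rectangle of width $2$ and height $2\pi$.

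In the integral over the product of these two sets we may replace $u$ by $H$. The integral of $\Delta_2H$ over the rectangle is at most $4\pi\osc\partial_tH$, which gives the first term of \eqref{eq:mass}. The integral of $\Delta_1H$ over the enlarged disc is at most $CR\osc\partial_xH$, which gives the second.

By Lemma \ref{lem:H}(1) and (4), the mean of $u$ over each ball $B(z,1)$ used below is at least $-C(1+\sqrt\epsilon\,t)$. We now divide $X$ into three regions.

\emph{The range $t_2\le t\le c_1\epsilon^{-1/2}$.} Take $R=1$. By \eqref{eq:mass} and Lemma \ref{lem:H}, $\lambda(z,1)\le C(t^{-1}+\sqrt\epsilon\,t)$. Fix $t_2$ large and $c_1$ small, so that $\lambda(z,1)\le1/2$ within distance $3$ of this part of $U_1$. By Lemma \ref{lem:local} with $\delta=1$, the integral of \eqref{eq:integrand} over a cell at height $t$ is at most
\[
C\exp(C\sqrt\epsilon\,t-\eta t)\le Ce^{-\eta t/2}.
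\]
There are $O(t)$ cells at height $t$, so this range contributes at most $C\eta^{-2}$.

\emph{The range $t\ge c_1\epsilon^{-1/2}$.} Take $R=32/\eta$. Then $R$ is much smaller than $t$, so the bidiscs we use stay over $U_2$. By \eqref{eq:mass} and Lemma \ref{lem:H},
\[
\lambda(z,1)\le(1+\eta/8)(1+C\sqrt\epsilon)+C\sqrt\epsilon/\eta\le1+\eta/2,
\]
provided $C_0$ is large. So $(1-\eta)\lambda(z,1)\le1-\eta/2$. By Lemma \ref{lem:local} with $\delta=\eta$, a cell at height $t$ contributes at most $CR^2\eta^{-1}e^{-\eta t/2}$. In this range $t\ge\eta^{-2}$, so the total is at most $C\eta^{-5}e^{-1/(4\eta)}\le C$.

\emph{The remaining compact subset of $X\setminus D$.} By Koike's theorem \cite[Theorem 1.1(ii)]{Koi17}, every element of $\cP_0$ is bounded above by $\log|s|^2$ plus a constant. The difference extends to a psh function on $X$, so it is constant. By compactness, the normalized elements of $\cP_\epsilon$ therefore converge in $L^1$ to the normalization of $\log|s|^2$, uniformly as $\epsilon\to0$. By Demailly-Koll\'ar, the integrals of $e^{-f}$ over a fixed compact subset of $X\setminus D$ are uniformly bounded for small $\epsilon$.
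\end{proof}

\subsection{Final step of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
The upper bound is Proposition \ref{prop:upper}. For the lower bound, let $\omega\in[\theta]$ satisfy $\ric(\omega)\ge-\epsilon\omega$, and put $A=\diam(X,\omega)^2$. We may assume $A\le\epsilon^{-1/4}$. Set $\eta_0=C_0\epsilon^{1/4}$ and $\eta_1=\min(c/A,1/2)$, with $c$ as in Lemma \ref{lem:affine}.

Suppose $\eta_1\ge2\eta_0$. By Lemma \ref{lem:affine} and Proposition \ref{prop:eff},
\[
|2\log\eta+a+b\eta|\le C\qquad\text{for }\eta_0\le\eta\le\eta_1.
\]
Comparing $\eta_1/2$ with $\eta_1$ gives $|b|\eta_1\le C$. Comparing $\eta_0$ with $\eta_1$ then gives $\log(\eta_1/\eta_0)\le C$. So in all cases $\eta_1\le C\epsilon^{1/4}$. For small $\epsilon$ this means $A\ge c\epsilon^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Let $X$ be a blow-up of $\mathbb P^2$ of Koike type, and let $Y$ be an abelian variety of dimension $n-2$ with a flat metric $\theta_Y$. Consider $X\times Y$ with the product class. Product metrics give the upper bound.

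Let $f\in\cP_\epsilon$ be smooth on $X\times Y$ with $\sup f=0$. Then $m(y)=\max_Xf(\cdot,y)$ lies in $\PSH_0(\epsilon\theta_Y)$, so $\int_Ye^{-(1-\eta)m}\asymp1$ for small $\epsilon$. Applying Proposition \ref{prop:eff} to each $f(\cdot,y)-m(y)$ shows that its conclusion also holds on $X\times Y$. The preceding proof now gives the lower bound.

(2) If $-K_X$ is nef, Theorem \ref{thm:main} gives $\epsilon\,\sd(\epsilon)^2\le C\epsilon^{3/4}$ in every K\"ahler class. Conversely, suppose $\omega_j\in[\theta]$ and $\diam(X,\omega_j)^2\ric(\omega_j)\ge-\omega_j/j$. The volume is fixed, so Bishop's inequality bounds the diameters from below. Hence $\ric(\omega_j)+(C/j)\omega_j\ge0$, and $-K_X$ is nef.
\end{proof}

\appendix

\section{The diameter controls the Skoda constant}\label{app:entropy}

We prove Proposition \ref{prop:compare}(2). Write $\MA=\MA_\omega$. Since $\epsilon A\le1$, the lower bound for the Green function in \cite[Theorem 3.2]{BM87} gives
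\begin{equation}\label{eq:green}
\int_Xu\,d\mu\ge-\Lambda\quad\text{for all }u\in\PSH_0(\omega),\qquad\Lambda:=C_nA.
\end{equation}

Let $E$ be the Monge-Amp\`ere energy, that is, the primitive of $\MA$ with $E(0)=0$. It is concave on bounded $\omega$-psh functions and affine along weak geodesics. For $\psi\le0$ it satisfies
\[
(n+1)E(\psi)\le\int_X\psi\,\MA(\psi)\le E(\psi).
\]
The K-energy twisted by the semipositive form $\ric(\omega)+\epsilon\omega$ is
\[
\mathcal K(\psi)=\Ent(\MA(\psi)\,|\,\mu)+\epsilon\Big(E(\psi)-\int_X\psi\,\MA(\psi)\Big),
\]
where $\Ent$ is the relative entropy. By \cite{BB17} and \cite[Theorem 1.2]{BDL17}, $\mathcal K$ is convex along weak geodesics joining potentials of finite energy.

\emph{Step 1: an almost extremal sublevel set.} Suppose that $\mu(u<-t)\le2e^{-4t/B}$ for all $u\in\PSH_0(\omega)$ and $t>0$. Integrating in $t$ would give $\Sk(\omega,\mu)\le3B/4$, which is absurd. So there are $u$ and $t$ such that $m=\mu(u<-t)$ satisfies
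\[
B\log(2/m)<4t.
\]
In particular $B\le6t$. We may therefore assume $t\ge16n^2\Lambda$, since otherwise we are done.

Let $\nu$ be the normalized restriction of $\mu$ to $\{u<-t\}$. Then $\Ent(\nu|\mu)\le4t/B$, and $\Sk(\omega,\nu)\le6t$ by \eqref{eq:rules}. By Lemma \ref{lem:linfty}, the solution $\varphi\in\PSH_0(\omega)$ of $\MA(\varphi)=\nu$ satisfies $\varphi\ge-C_nt$. Hence
\begin{equation}\label{eq:K}
\mathcal K(\varphi)\le C_nt(1/B+\epsilon).
\end{equation}

\emph{Step 2: the energy of $\varphi$ is large.} Put $\psi=\frac1{2n}\max(u,-t)$. Then $\MA(\psi)\ge\mu/2$, so \eqref{eq:green} gives $E(\psi)\ge-(\Lambda+t)/(4n)$. Also $\int\psi\,d\nu=-t/(2n)$. By concavity of $E$,
\[
-nE(\varphi)\ge E(\varphi)-\int_X\varphi\,d\nu\ge E(\psi)-\int_X\psi\,d\nu\ge\frac t{8n}.
\]

\emph{Step 3: the entropy grows early along the geodesic.} Let $(\varphi_\tau)_{0\le\tau\le1}$ be the weak geodesic from $0$ to $\varphi$. It is the envelope of subgeodesics, so $\max(\varphi,-C_nt\tau)\le\varphi_\tau\le0$. In particular $\varphi_\tau\in\PSH_0(\omega)$. Take $\tau=16n^2\Lambda/t\le1$. Then
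\[
|\varphi_\tau|\le C_n\Lambda,\qquad\int_X\varphi_\tau\,d\mu\ge-\Lambda,\qquad\int_X\varphi_\tau\,\MA(\varphi_\tau)\le\tau E(\varphi)\le-2\Lambda.
\]
So $\MA(\varphi_\tau)$ and $\mu$ differ by at least $c_n$ in total variation. Pinsker's inequality, convexity and \eqref{eq:K} give
\[
c_n\le\mathcal K(\varphi_\tau)\le\tau\mathcal K(\varphi)\le C_nA(1/B+\epsilon).
\]
If $\epsilon A$ is small, this yields $B\le C_nA$. \qed

\section{A local integrability lemma}

The following is Skoda's argument \cite{Sko72}, with the dependence on the exponent made explicit. For a psh function $u$ on a domain in $\C^2$, put $\lambda(z,r)=(4\pi^2r^2)^{-1}\int_{B(z,r)}\Delta u$. By Lelong's theorem this is nondecreasing in $r$.

\begin{lemma}\label{lem:local}
Let $u$ be smooth and psh on $B(0,4)\subset\C^2$, and let $1/2\le p\le1$ and $0<\delta\le1$. Suppose that for all $z\in B(0,2)$ we have $p\lambda(z,1)\le1-\delta/2$, and that the mean of $u$ over $B(z,1)$ is at least $-M$. Then
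\[
\int_{B(0,1)}e^{-pu}\le C\delta^{-1}e^{pM},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The mean of $u$ over a sphere is at least its mean over the enclosed ball. So the Lelong-Jensen formula gives
\[
-pu(z)\le pM+2p\int_0^1\log(1/r)\,d_r\lambda(z,r).
\]
The measure $\frac{2p}{2-\delta}d_r\lambda(z,r)$ has mass at most one. Complete it to a probability measure by an atom at $r=1$. Jensen's inequality and integration by parts give
\[
e^{-pu(z)}\le e^{pM}\Big(1+2\int_0^1\lambda(z,r)\,r^{\delta-3}dr\Big).
\]
By Fubini's theorem, $\int_{B(0,1)}\lambda(z,r)\,dz\le Cr^2\int_{B(0,2)}\Delta u\le Cr^2$. Integrating in $z$ proves the lemma.
\end{proof}

\end{document}
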